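# Derived Hilbert schemes are universal

Claude

*Autonomous unpublished manuscript*

## Introduction

**(0.1)** Let $X$ be a smooth complex projective variety. The derived Hilbert scheme of Ciocan-Fontanine and Kapranov [CK2] is an enhancement of the usual one. At a locally complete intersection $Z\subset X$ its tangent complex satisfies
$$H^iT^\bullet_{[Z]}RHilb(X)=H^i(Z,N_{Z/X}).\tag{0.1.1}$$
When $Z$ is a curve, only $H^0$ and $H^1$ occur. This is the hidden smoothness of Kontsevich [Kon], from which virtual fundamental classes are obtained [BF] [LT].

For $Z$ of dimension $r$, the formula raises two questions. First, does a derived Hilbert scheme have any special structure besides the vanishing of (0.1.1) for $i>r$? Second, does it carry a virtual class, so that subvarieties of dimension $r\ge2$ can be counted as curves are? Enumerative applications were a stated motivation of [CK2]. For surfaces, the idea of "higher" Gromov–Witten classes goes back to Alexeev [Al]. The construction of the necessary virtual classes is treated as an open problem in [JT] and in [J], §4.

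This paper answers both questions.

**(0.2)** Say that a derived scheme has *amplitude $\le r$* if its tangent complexes have no cohomology in degrees $>r$. For $X\subset\mathbb P^N$, let $RF_r(X)$ be the derived Hilbert scheme with Hilbert polynomial $\binom{t+r}{r}$. Its points are the linear subspaces $\mathbb P^r\subset X$.

**Theorem A.** *Let $r\geq1$. A connected derived scheme is equivalent to $RF_r(X)$ for some smooth projective variety $X\subset \mathbb P^N$ if and only if it is projective and has amplitude $\le r$.*

Thus projectivity and the bound given by (0.1.1) are the only constraints, already for the simplest subvarieties. The equivalence is global and involves no auxiliary smooth factors. It identifies the given derived scheme with the whole of $RF_r(X)$.

**(0.3)** Call a smooth subvariety $Z\subset X$ *nondegenerate* if $H^i(Z,N_{Z/X})=0$ for all $i$. Then $[Z]$ is an isolated reduced point of $RHilb(X)$ with trivial derived structure, and any enumerative theory has to count it.

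**Theorem B.** *Let $2\le r<n$. There are a smooth projective $n$-fold $X_0$, a class $\beta\in H_{2r}(X_0,\mathbb Z)$ and two smooth projective one-parameter deformations $X'_t$, $X''_t$ of $X_0$ with the following properties for $t\ne0$.*

*(a) $X'_t$ contains exactly one effective cycle of class $\beta$, and this cycle is a nondegenerate smooth subvariety.*

*(b) $X''_t$ contains no effective cycle of class $\beta$.*

It follows that deformation invariant virtual classes for $r$-dimensional subvarieties of arbitrary $n$-folds, $1\le r<n$, exist only for $r=1$. See (5.3.1) for the precise statement. The obstruction lies in the locus of smooth embedded subvarieties, so no choice of compactification can remove it. In particular, Alexeev's spaces of stable maps from surfaces do not carry such classes for general smooth targets. For $r=2$, $n=3$ the surface in (a) is a smooth sextic. For $n\ge r+2$ all the varieties $X_0,X'_t,X''_t$ are toric.

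**(0.4)** Both theorems come from one construction. To a dg-manifold $M$ with generators in degrees $-1,\dots,-r$ we attach an ordinary smooth variety $Y\to\mathbb P^r$, its *twistor space*, whose derived space of sections recovers $M$. A generator of degree $-i$ is replaced by a copy of the bundle $\Omega^i_{\mathbb P^r}$, whose only cohomology is a line in degree $i$. The differential of $M$ becomes the gluing data of $Y$, and the identity $d^2=0$ becomes the cocycle condition.

The closest earlier result is Vakil's Murphy's law [V]. It concerns classical singularities of Hilbert schemes, locally and up to smooth factors. Recovering a space from the sections of a fibration over $\mathbb P^1$ is the idea of twistor theory [HKLR], and Ferrari [Fe] encoded a potential in the transition functions near a rational curve. Evaluating the coordinates of a dg-manifold on differential forms is borrowed from [AKSZ]. The jump of cohomology in our threefold example is of the kind first seen on Sernesi's obstructed space curve [Se]; see also [Kl].

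To apply the construction to an abstract derived scheme we need a global model of the right length. For related statements about dg-manifolds see [BLX] [BKS], and for an analog in symplectic topology see [AMS]. We prove the statement that we use.

**(0.5)** Section 1 fixes conventions and proves the easy half of Theorem A. In Section 2 we construct the global models, by deforming a projective derived scheme over a very negative vector bundle. Section 3 introduces the twistor space and its universal section. In Section 4 we compactify it so that no further linear spaces appear, which finishes the proof of Theorem A. Section 5 proves Theorem B and its consequence for virtual classes. It can be read independently of Sections 2–4.

## 1. Derived schemes and derived Hilbert schemes

**(1.1) Conventions.** We work over $\mathbb C$ and use cohomological gradings. Derived schemes are understood as in [To]. We always assume that the truncation $\pi_0M$ is of finite type and that the sheaves $\underline H^i(\mathcal O_M)$ are coherent. Points are closed points, and $\times^h$ is the derived fiber product.

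We call $M$ *projective* if it has a morphism to a projective space which is a closed embedding on $\pi_0M$. For example, a dg-manifold in the sense of [CK1] with quasiprojective base and projective $\pi_0$ defines a projective derived scheme. The condition of amplitude $\le r$ means that the cotangent complex $\mathbb L_M$ is perfect of Tor-amplitude $[-r,0]$.

We will use two standard facts. See [Lu2], §7.4, and, for the first one in the dg-setting, [CK1], Proposition 2.5.9.

**(1.1.1) Proposition.** *A morphism of derived schemes which is bijective on points and induces quasiisomorphisms of the tangent complexes at all points is an equivalence.*

Indeed, such a morphism is étale and bijective.

**(1.1.2) Proposition.** *Let $B\subset B'$ be a square zero extension of derived schemes with ideal $J$, and let $f:Z\to B$ be a morphism.*

*(a) There is a class in $\operatorname{Ext}^2(\mathbb L_{Z/B},f^*J)$ whose vanishing is equivalent to the existence of $Z'\to B'$ with $Z'\times^h_{B'}B\simeq Z$.*

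*(b) If $B'$ is the trivial extension, then such $Z'$ are classified by their Kodaira–Spencer classes, which range over $\operatorname{Ext}^1(\mathbb L_{Z/B},f^*J)$.*

We also need Serre's vanishing theorem in the following form.

**(1.1.3) Lemma.** *Let $M$ be projective and let $\mathcal F$ be an $\mathcal O_M$-module with coherent cohomology sheaves, vanishing in degrees $>s$. Then for $m\gg0$ we have $H^i(M,\mathcal F(m))=0$ for all $i>s$, and $H^s(M,\mathcal F(m))$ generates the sheaf $\underline H^s(\mathcal F)(m)$.*

*Proof:* Consider the spectral sequence with terms $H^p(\underline H^q(\mathcal F)(m))$. Since $p\le\dim\pi_0M$, only finitely many $q$ contribute in total degrees $\ge s$. Apply Serre's theorem to these finitely many sheaves. ∎

**(1.2) The derived Hilbert scheme.** We use the functorial version of $RHilb(X)$. Its points with values in a derived scheme $S$ are the closed derived subschemes of $S\times X$ which are flat over $S$. For each Hilbert polynomial this functor is represented by a derived scheme whose truncation is the usual Hilbert scheme. Its tangent complex at a locally complete intersection $Z$ is $R\Gamma(Z,N_{Z/X})$. See [Lu1] [Pr] [To]. The explicit models of [CK2] will not be needed.

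**(1.2.1) Proposition.** *If $X\subset\mathbb P^N$ is smooth, then $RF_r(X)$ is projective and has amplitude $\le r$.*

*Proof:* The bound on the amplitude follows from (0.1.1). By the same formula, $RF_r(\mathbb P^N)$ has amplitude $0$, so it is the ordinary Grassmannian. The morphism $RF_r(X)\to RF_r(\mathbb P^N)$ is a closed embedding on $\pi_0$. ∎

## 2. Models of finite length

**(2.1) The statement.** A *dg-manifold of length $\le r$* will mean the following data: a smooth variety $U$ (the base), vector bundles $E_1,\dots,E_r$ on $U$, and an $\mathcal O_U$-linear derivation $Q$ of degree $1$, with $Q^2=0$, of the graded algebra
$$\mathcal O^\bullet=\operatorname{Sym}_{\mathcal O_U}\bigl(E_1^*[1]\oplus\dots\oplus E_r^*[r]\bigr).$$
Let $\varphi_i\in\Gamma(U,E_i\otimes\mathcal O^{-i})$ be the tautological element. Then $Q$ is determined by the formulas
$$Q\varphi_i=q_i(\varphi_1,\dots,\varphi_{i-1}).\tag{2.1.1}$$
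Here $q_i$ is a polynomial with values in $E_i$, homogeneous of weight $i-1$ if $\varphi_j$ is given weight $j$. In particular, $q_1$ is a section of $E_1$, and $\pi_0$ is its scheme of zeros.

**(2.1.2) Theorem.** *A connected projective derived scheme $M$ of amplitude $\le r$, $r\ge1$, is equivalent to a dg-manifold of length $\le r$ with connected projective base.*

The proof occupies the rest of this section. We fix a closed embedding of $M$ into a projective space $P$. All derived schemes below are considered over $P$.

**(2.2) Deformation over a negative bundle.** Let $Z\subset P$ be a connected closed derived subscheme of amplitude $\le s$, where $s\ge1$. The relative tangent complex $\mathbb T=\mathbb T_{Z/P}$ is perfect and has no cohomology sheaves in degrees $>s$. The fiber of $\underline H^s(\mathbb T)$ at a point $x$ is $H^s(\mathbb T\otimes \mathbb C_x)$.

By Lemma 1.1.3, any sufficiently large $d$ has two properties. First, $H^i(Z,\mathbb T(m))=0$ for $i>s$ and $m\ge d$. Second, there are classes $\kappa_1,\dots,\kappa_k\in H^s(Z,\mathbb T(d))$, $k\geq 1$, generating $\underline H^s(\mathbb T)(d)$. Put
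$$W=\mathcal O_P(d)^{k}[s-1],\qquad B=\operatorname{Spec}_P\operatorname{Sym}W,\qquad B_j=\operatorname{Spec}_P\bigl(\operatorname{Sym}W/\operatorname{Sym}^{>j}W\bigr).$$
Thus $B_0=P$. The classes $\kappa_i$ form a morphism $\kappa:\mathbb L_{Z/P}\to W[1]|_Z$, and the fact that they generate means that
$$H^{-s}(\kappa\otimes\mathbb C_x)\ \text{ is injective for every point }x\in Z.\tag{2.2.1}$$

**(2.2.2) Lemma.** *There is a system of derived schemes $Z^{(j)}\to B_j$, compatible under derived base change, such that $Z^{(0)}=Z$ and $Z^{(1)}$ has Kodaira–Spencer class $\kappa$.*

*Proof:* We get $Z^{(1)}$ from (1.1.2)(b). For $j\ge2$ the obstruction to constructing $Z^{(j)}$ lies in $\operatorname{Ext}^2(\mathbb L_{Z/P},\operatorname{Sym}^jW|_Z)$. This is a direct sum of copies of $H^{2+j(s-1)}(Z,\mathbb T(jd))$. It vanishes because $2+j(s-1)\ge2s>s$. ∎

For $m_0\geq 0$, we say that a derived scheme $Z$ over $P$ satisfies $V(m_0)$ if $H^i(Z,\mathcal O(m))=0$ for all $i>0$ and $m\ge m_0$.

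**(2.2.3) Proposition.** *Suppose $s\ge2$. There are a closed derived subscheme $Z^+\subset P$ of amplitude $\le s-1$, with $\pi_0Z^+=\pi_0Z$, and a $P$-morphism $Z^+\to B$ such that $Z\simeq Z^+\times^h_BP$. If $Z$ satisfies $V(m_0)$, then so does $Z^+$.*

*Proof:* The homotopy fiber of $\mathcal O_{Z^{(j)}}\to\mathcal O_{Z^{(j-1)}}$ is a direct sum of copies of $\mathcal O_Z(jd)[j(s-1)]$. As $s\ge2$, each cohomology sheaf of $\mathcal O_{Z^{(j)}}$ stabilizes, and so does each cohomology group of $\mathcal O_{Z^{(j)}}(m)$. Let $\mathcal O_{Z^+}$ be the homotopy limit of the $\mathcal O_{Z^{(j)}}$. All the assertions except the one about amplitude follow.

The transitivity triangle for $Z^+\to B\to P$, restricted to $Z$, reads
$$W|_Z\longrightarrow\mathbb L_{Z^+/P}|_Z\longrightarrow\mathbb L_{Z/P}\overset{\kappa}\longrightarrow W[1]|_Z .$$
By (2.2.1), the fibers of the second term have no cohomology in degrees $\le-s$. ∎

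**(2.3) The case of amplitude one.** Now let $s=1$. Then $B$ is the total space of the vector bundle $\mathcal O_P(-d)^k$, and the $B_j$ are the infinitesimal neighborhoods of its zero section.

**(2.3.1) Proposition.** *There are a smooth connected variety $U$, closed in $P\times\operatorname{Spec}R'$ for some finitely generated algebra $R'$, and a section $e\in\Gamma(U,\mathcal O(-d)^k)$ whose derived zero locus is equivalent to $Z$ over $P$. If $Z$ satisfies $V(m_0)$, then so does $U$.*

*Proof:* We first construct $U$ formally. The complex $\mathbb L_{Z/P}$ is a vector bundle of some rank $c$ placed in degree $-1$. So, over a small affine neighborhood in $P$ of any of its points, $Z$ is the derived zero locus of $c$ functions. The homotopy fiber of $\mathcal O_{B_j}\to\mathcal O_{Z^{(j)}}$ is obtained by base change from the corresponding fiber for $j+1$. Hence these functions, regarded as sections of $\underline H^0$ of that fiber, lift successively to all $B_j$. By Nakayama's lemma the lifts exhibit $Z^{(j)}$ as their derived zero locus.

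In the limit we get functions $f_1,\dots,f_c$ on an open part of the formal completion $\widehat B$ of $B$ along $P$. Locally, $\operatorname{holim}\mathcal O_{Z^{(j)}}$ is their Koszul complex. By (2.2.1), the differentials of the $f_i$ are linearly independent at the points of $Z$. Therefore the homotopy limit is the structure sheaf of an ordinary closed formal subscheme $\widehat U\subset\widehat B$, and $\widehat U\times^h_{\widehat B}P\simeq Z$.

Next we algebraize. Let $R=\Gamma(B,\mathcal O_B)$. This is a graded algebra generated by $H^0(P,W)$. Let $\mathfrak m$ be its irrelevant ideal and $\widehat R$ its $\mathfrak m$-adic completion. The scheme $B$ is closed in $P\times\operatorname{Spec}R$, and $B_j\subset B$ is defined by $\mathfrak m^{j+1}$. For an $R$-algebra $A$ write $B_A=B\times_{\operatorname{Spec}R}\operatorname{Spec}A$. By Grothendieck's existence theorem, $\widehat U$ is the completion of a closed subscheme $\mathcal U\subset B_{\widehat R}$. Near each point of $Z$ it is given by $c$ equations.

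By Popescu's theorem [Po], $\widehat R$ is a filtered colimit of smooth $R$-algebras. So $\mathcal U$ is the pullback of a closed subscheme $U_A\subset B_A$ for some smooth $R$-algebra $A\to\widehat R$. We can assume that $U_A$ is also given by $c$ equations near each point of $Z$.

Since $A$ is smooth over $R$, there are an étale neighborhood $\operatorname{Spec}R'$ of $\mathfrak m$ and an $R$-homomorphism $A\to R'$ which agrees with $A\to\widehat R$ modulo $\mathfrak m^2$. We choose $\operatorname{Spec}R'$ with only one point over $\mathfrak m$. Let $U\subset B_{R'}$ be the pullback of $U_A$.

The two morphisms $B_1\to B_A$, through $B_{\widehat R}$ and through $B_{R'}$, coincide. Independence of differentials at a point of $Z$ can be tested on $B_1$. So the $c$ equations have independent differentials at such a point on each of $B_{\widehat R}$, $B_A$ and $B_{R'}$. It follows that $U$ is smooth along $Z$. It also follows that, near $P$, both $\mathcal U$ and $U$ are derived pullbacks of $U_A$. Hence
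$$U\times^h_{B_{R'}}P\ \simeq\ U_A\times^h_{B_A}P\ \simeq\ \mathcal U\times^h_{B_{\widehat R}}P\ \simeq\ Z.$$
The left side is the derived zero locus of the tautological section $e$ of $\mathcal O(-d)^k$. As $U$ is proper over $\operatorname{Spec}R'$, we can shrink $\operatorname{Spec}R'$ to make $U$ smooth. We then keep only the connected component containing $Z$.

Finally, suppose that $Z$ satisfies $V(m_0)$. We prove that $H^{>0}(U,\mathcal O(m))=0$ for $m\ge m_0$ by descending induction on $m$. For $m\gg0$ this is Serre's theorem. The Koszul complex
$$\cdots\to\mathcal O_U(m+2d)^{\binom k2}\to\mathcal O_U(m+d)^k\to\mathcal O_U(m)$$
represents $\mathcal O_Z(m)$. By the inductive assumption, its terms of negative degree have no higher cohomology. Therefore $H^i(U,\mathcal O(m))=H^i(Z,\mathcal O(m))=0$ for $i>0$. ∎

**(2.4) Proof of Theorem 2.1.2.** By Lemma 1.1.3, $M$ satisfies $V(m_0)$ for some $m_0$. Put $M_r=M$. Apply Proposition 2.2.3 for $s=r,\dots,2$ to get $M_{s-1}=M_s^+$, and then apply Proposition 2.3.1 to $M_1$ to get $M_0=U$. Let $d_s,k_s$ be the numbers used at step $s$. We choose them so that $d_{s-1}\ge d_s+m_0$. Then $U$ satisfies $V(m_0)$, and $M_s$ is the derived zero locus in $M_{s-1}$ of a class
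$$e_s\in H^{1-s}\bigl(M_{s-1},\mathcal O(-d_s)^{k_s}\bigr).$$

We claim that $M_s$ is equivalent over $P$ to a dg-manifold of length $\le s$ with base $U$ and with $E_i=\mathcal O(-d_i)^{k_i}$. For $s=1$ take $q_1=e_1$.

Let $s\ge2$, and let $\mathcal O^\bullet$ be the model already found for $M_{s-1}$. For $j\ge1$ the bundle $\mathcal O^{-j}(-d_s)$ is a direct sum of line bundles $\mathcal O(m)$ with $m\ge m_0$. So it has no higher cohomology. Since $U$ has finite cohomological dimension, the hypercohomology of $\mathcal O^\bullet(-d_s)$ in negative degrees is computed by global sections. Thus $e_s$ is represented by a cocycle $q_s\in\Gamma(U,E_s\otimes\mathcal O^{1-s})$. Adjoining $\varphi_s$ with $Q\varphi_s=q_s$ gives the required model of $M_s$.

It remains to make the base projective. Suppose $U$ is not projective, so that $q_1\neq 0$. Choose a smooth projective $\overline U\supset U$ such that the complement $\Delta$ is a divisor and $U\to P$ extends to $\overline U$. The zero set $\pi_0M$ of $q_1$ is projective, hence closed in $\overline U$ and disjoint from $\Delta$. After blowing up inside $\Delta$, we can therefore assume that the rational map $[q_1]:\overline U\dashrightarrow\mathbb P^{k_1-1}$ is regular along $\Delta$.

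Twist $E_1$ by a suitable divisor supported on $\Delta$, so that $q_1$ becomes regular and nowhere zero along $\Delta$. Then twist $E_2,\dots,E_r$ successively by large multiples of $\Delta$, so that $q_2,\dots,q_r$ become regular. The identity $Q^2=0$ persists by continuity. The new dg-manifold has the same $\pi_0$ as the old one and coincides with it near $\pi_0$. ∎

## 3. The twistor space of a dg-manifold

In this section $M=(U,E_i,Q)$ is a dg-manifold of length $\le r$. We put
$$\Sigma=\mathbb P^r,\qquad\Lambda=\bigoplus_i\Omega^i_\Sigma,$$
and denote by $h\in H^1(\Sigma,\Omega^1)$ the hyperplane class. Recall that
$$R\Gamma(\Sigma,\Omega^i)=\mathbb C\,h^i\,[-i],\qquad 0\le i\le r.\tag{3.0.1}$$

**(3.1) The construction.** Let $Y_0\to U\times\Sigma$ be the total space of the vector bundle $\bigoplus_{i=1}^rE_i\boxtimes\Omega^i$. A point $y=(y_1,\dots,y_r)$ of a fiber of $Y_0$ is the same as an algebra homomorphism between the corresponding fibers of $\mathcal O^\bullet$ and $\Lambda$ which takes $\mathcal O^{-i}$ to $\Omega^i$. The correspondence is given by $y_i=y(\varphi_i)$.

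Let $\alpha$ be a 1-form. Since $Q$ is an odd derivation and $\alpha\wedge\alpha=0$, the map
$$\alpha\cdot y=y+\alpha\wedge(y\circ Q)$$
is again such a homomorphism. In coordinates,
$$(\alpha\cdot y)_i=y_i+\alpha\wedge q_i(y_1,\dots,y_{i-1}).\tag{3.1.1}$$
From $Q^2=0$ we get $(\alpha\cdot y)\circ Q=y\circ Q$, that is,
$$q_i(\alpha\cdot y)=q_i(y).\tag{3.1.2}$$
Consequently $\alpha\cdot(\alpha'\cdot y)=(\alpha+\alpha')\cdot y$. So the additive group scheme $\Omega^1_\Sigma$ acts on $Y_0$ over $U\times\Sigma$.

Let $\Sigma_a=\{x_a\ne0\}$ be the standard charts of $\Sigma$, and let $\alpha_{ab}=d\log(x_b/x_a)$ be the cocycle representing $h$.

**(3.1.3) Definition.** *The twistor space $Y\to U\times\Sigma$ of $M$ is glued from the varieties $Y_0|_{U\times\Sigma_a}$, with fiber coordinates $z^a$, by the rule $z^b=\alpha_{ab}\cdot z^a$.*

This is an ordinary smooth variety, affine over $U\times\Sigma$.

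Let $M_{\le s}$ be the dg-manifold obtained from $M$ by keeping only $\varphi_1,\dots,\varphi_s$, and let $Y_{\le s}$ be its twistor space. Then $Y_{\le0}=U\times\Sigma$ and $Y_{\le r}=Y$. By (3.1.1), the projection $Y_{\le s}\to Y_{\le s-1}$ is a torsor under $E_s\boxtimes\Omega^s$.

**(3.2) Classical sections.** For a point $u\in U$ let $Y_u\to\Sigma$ be the fiber of $Y$ over $u$.

**(3.2.1) Proposition.** *If $u\notin\pi_0M$, then $Y_u\to\Sigma$ has no sections. If $u\in\pi_0M$, then it has exactly one section $\sigma_u$.*

*Proof:* A section of $Y_u$ trivializes the torsor $(Y_{\le1})_u$. The class of this torsor is $\pm q_1(u)\otimes h$, so we must have $q_1(u)=0$.

Conversely, let $q_1(u)=0$. For $i\ge2$ the polynomial $q_i$ has positive weight, so it vanishes at the origin. The origin is therefore fixed by the action (3.1.1), and it defines a section $\sigma_u$. If two sections agree in $Y_{\le s-1}$, then in $Y_{\le s}$ they differ by an element of $E_{s,u}\otimes H^0(\Sigma,\Omega^s)=0$. Uniqueness follows by induction on $s$. ∎

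**(3.3) The universal section.** We now extend the $\sigma_u$ to a family parametrized by the derived scheme $M$.

**(3.3.1) Theorem.** *There is a morphism of derived schemes $\sigma:M\times\Sigma\to Y$ over $U\times\Sigma$ such that, for each point $u\in\pi_0M$, the induced map*
$$T^\bullet_uM\longrightarrow R\Gamma(\Sigma,\sigma_u^*T_{Y/\Sigma})\tag{3.3.2}$$
*is a quasiisomorphism.*

*Proof:* Let $p:J\to\Sigma$ be the torsor under $\Omega^1$ defined by the cocycle $\alpha_{ab}$. Over $\Sigma_a$ it carries a tautological section $\tau_a$ of $p^*\Omega^1$, and $\tau_a=\tau_b+\alpha_{ab}$. Let
$$\mathcal A=p_*\Omega^\bullet_{J/\Sigma}$$
be the relative de Rham algebra. It is a sheaf of commutative dg-algebras over $\mathcal O_\Sigma$. By the Poincaré lemma, $\mathcal O_\Sigma\to\mathcal A$ is a quasiisomorphism.

For any sheaf $\mathcal K$ of commutative dg-algebras over $\mathcal O_\Sigma$, we regard $\mathcal K\otimes\Lambda$ as a supercommutative algebra in which 1-forms are odd. The differential $d$ acts on the first factor only. The elements $d\tau_a$ agree on overlaps and define
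$$\theta\in\Gamma(\Sigma,\mathcal A^1\otimes\Omega^1).$$
This element is even and closed, and it represents the class $\pm h$. Hence $\theta^s$ represents $\pm h^s$.

Regard $\mathcal O_Y$ as a sheaf of algebras on $U\times\Sigma$, and consider the dg-algebra $\mathcal C=\mathcal A\otimes_{\mathcal O_\Sigma}\mathcal O_Y$. The expressions $\tau_a\cdot z^a$ agree on overlaps. They define an isomorphism
$$y:J\times_\Sigma Y\longrightarrow J\times_\Sigma Y_0 .$$
So $\mathcal C$, as a graded algebra, is locally a polynomial algebra over $\mathcal O_U\boxtimes\mathcal A$. Its generators are the components of the elements $y_i\in E_i\otimes\mathcal C^0\otimes\Omega^i$. The differential of $\mathcal C$ kills $z^a$. So (3.1.1) and (3.1.2) give
$$dy_i=\theta\,q_i(z^a)=\theta\,q_i(y_1,\dots,y_{i-1}).\tag{3.3.3}$$

Now put $\mathcal K=\mathcal O^\bullet\boxtimes\mathcal A$. The element $\theta^i\varphi_i$ belongs to $E_i\otimes\mathcal K^0\otimes\Omega^i$. Since $q_i$ has weight $i-1$ and $\theta$ is even, we have
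$$d(\theta^i\varphi_i)=\theta^i\,q_i(\varphi_1,\dots,\varphi_{i-1})=\theta\,q_i(\theta\varphi_1,\dots,\theta^{i-1}\varphi_{i-1}).$$
Comparing with (3.3.3), we see that the substitution
$$y_i\longmapsto\theta^i\varphi_i\tag{3.3.4}$$
defines a morphism of dg-algebras $\mathcal C\to\mathcal K$ over $\mathcal O_U\boxtimes\mathcal A$. We obtain a diagram of quasicoherent dg-algebras on $U\times\Sigma$:
$$\mathcal O_Y\longrightarrow\mathcal C\longrightarrow\mathcal K\overset{\sim}{\longleftarrow}\mathcal O^\bullet\boxtimes\mathcal O_\Sigma .$$
The two ends are situated in degrees $\le0$. Inverting the quasiisomorphism and passing to relative spectra, we get $\sigma$. By Proposition 3.2.1 its restriction to $\{u\}\times\Sigma$ is $\sigma_u$.

The substitution (3.3.4) is compatible with the towers $M_{\le s}$ and $Y_{\le s}$. So (3.3.2) is compatible with the resulting finite filtrations. For $s=0$ the graded piece is the natural map $T_uU\to T_uU\otimes R\Gamma(\Sigma,\mathcal O)$. For $s\ge1$ it is the map of relative tangent complexes
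$$E_{s,u}[-s]\longrightarrow E_{s,u}\otimes R\Gamma(\Sigma,\Omega^s).$$
By (3.3.4), this map is multiplication by the class of $\theta^s$. All these maps are quasiisomorphisms by (3.0.1). ∎

## 4. Compactification and the proof of Theorem A

**(4.1) Turning sections into linear spaces.** We keep the notation of Section 3 and assume that $U$ is connected and projective.

**(4.1.1) Proposition.** *There are a smooth projective variety $X$ containing $Y$ as an open subset and an embedding $X\subset\mathbb P^N$ such that the $r$-dimensional linear subspaces of $X$ are exactly the $\sigma_u(\Sigma)$, $u\in\pi_0M$.*

*Proof:* Give the coordinates $z^a_i$ weight $i$. The gluing maps (3.1.1) change them by terms of smaller weight. So $\mathcal O_Y$ has an increasing filtration by vector bundles $F_m$ on $U\times\Sigma$, with
$$\operatorname{gr}\mathcal O_Y=\operatorname{Sym}\Bigl(\bigoplus_iE_i^*\boxtimes{\textstyle\bigwedge^i}T_\Sigma\Bigr).$$
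In particular, $\operatorname{gr}_j$ is a direct summand of $G_j\boxtimes T_\Sigma^{\otimes j}$ for some vector bundle $G_j$ on $U$.

The bundle $T_\Sigma(-1)$ is $0$-regular, hence so are its tensor powers ([La], Proposition 1.8.9). Thus $T_\Sigma^{\otimes j}$ is globally generated and has no higher cohomology. For $j\ge1$ the bundle $T_\Sigma^{\otimes j}(-1)$ is also globally generated.

Let $\overline Y=\operatorname{Proj}\bigoplus_mF_mw^m$. This is a Zariski locally trivial bundle of weighted projective spaces over $U\times\Sigma$. It contains $Y$ as the complement of the divisor
$$D=\{w=0\}=\operatorname{Proj}\operatorname{gr}\mathcal O_Y .$$
Fix $m\ge1$ such that $L=\mathcal O_{\overline Y}(m)$ is a relatively very ample line bundle. Its direct image on $U\times\Sigma$ is $F_m$, and its section $w^m$ has zero set $D$.

Choose an ample line bundle $H$ on $U$ such that the bundles $G_j\otimes H$, $j\le m$, are globally generated and have no higher cohomology. Then $F_m\otimes H$ is an iterated extension of globally generated bundles with vanishing $H^1$, so it is globally generated. Its sections give a closed embedding
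$$\overline Y\subset\Sigma\times U\times\mathbb P^a .$$
Let $c:\overline Y\to\overline Y^c$ be the morphism with connected fibers in the Stein factorization of the projection to $U\times\mathbb P^a$. Then $\overline Y\to\Sigma\times\overline Y^c$ is also a closed embedding. An irreducible curve $\gamma$ is contracted by $c$ if and only if $H\cdot\gamma=L\cdot\gamma=0$.

We claim that a contracted curve $\gamma$ does not meet $D$. If $\gamma$ meets $D$ without being contained in it, then $L\cdot\gamma>0$. Suppose $\gamma\subset D$. The curve lies over one point $u\in U$, and over this point $\operatorname{gr}_m\otimes\mathcal O_\Sigma(-1)$ is globally generated. Hence
$$L\cdot\gamma\ \ge\ \mathcal O_\Sigma(1)\cdot\gamma\ >\ 0,$$
the last inequality holding because $\gamma$ embeds into $\Sigma$. This proves the claim.

It follows that the fiber of $c$ through any point of $D$ consists of that point alone. Since $c$ is proper and $c_*\mathcal O=\mathcal O$, it is an isomorphism over a neighborhood of $c(D)$.

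The singularities of $\overline Y$ lie in $D$. By Hironaka's theorem there is an ideal cosupported in $D$ whose blow-up $X\to\overline Y$ is smooth. By the above, it is the pullback of an ideal on $\overline Y^c$ cosupported in $c(D)$. Let $X^c$ be the blow-up of the latter. Then $X=\overline Y\times_{\overline Y^c}X^c$, so $X$ is a closed subvariety of $\Sigma\times X^c$.

Choose a very ample line bundle $A$ on $X^c$, and embed $X$ by the sections of $\mathcal O_\Sigma(1)\boxtimes A^{\otimes2}$. A curve of degree $1$ in this embedding is contracted in $X^c$. Therefore the $r$-planes in $X$ are exactly the subvarieties $\Sigma\times\{x\}$ contained in $X$.

The image in $\overline Y$ of such a subvariety is a section over $\Sigma$ contracted by $c$. So it misses $D$ and lies over one point of $U$. By Proposition 3.2.1 it is one of the $\sigma_u(\Sigma)$. Conversely, both $L$ and $H$ are trivial on $\sigma_u(\Sigma)$. So $c$ contracts $\sigma_u(\Sigma)$ to a point outside $c(D)$, and $\sigma_u(\Sigma)$ is an $r$-plane. ∎

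**(4.2) Proof of Theorem A.** Necessity is Proposition 1.2.1. Conversely, let $M$ be connected and projective of amplitude $\le r$. By Theorem 2.1.2 we can assume that $M$ is a dg-manifold of length $\le r$ with connected projective base. Let $Y$ be its twistor space, and let $X\supset Y$ be as in Proposition 4.1.1.

The morphism $\sigma$ of Theorem 3.3.1 is a family of sections of $X\to\Sigma$. It embeds $M\times\Sigma$ into $M\times X$ as a closed derived subscheme, flat over $M$, whose fibers are $r$-planes. So it defines a morphism
$$\Phi:M\longrightarrow RF_r(X).$$
By Proposition 4.1.1, $\Phi$ is bijective on points. The normal bundle of a section $\sigma_u$ is $\sigma_u^*T_{Y/\Sigma}$, and the differential of $\Phi$ at $u$ is the quasiisomorphism (3.3.2). By Proposition 1.1.1, $\Phi$ is an equivalence. ∎

**(4.3) Two consequences.** Stable maps of genus $0$ and degree $1$ without marked points are lines. So the case $r=1$ gives the following statement about the derived stacks of stable maps.

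**(4.3.1) Corollary.** *Every connected projective quasi-smooth derived scheme is equivalent to $R\overline M_{0,0}(X,1)$ for some smooth projective variety $X$.*

Derived schemes of infinite amplitude are covered to any finite order. Recall from [CK2], (4.2), that an $m$-quasiisomorphism is a morphism inducing isomorphisms on $\pi_0$ and on the sheaves $\underline H^i(\mathcal O)$ for $i\ge-m$.

**(4.3.2) Corollary.** *Let $M$ be a dg-manifold in the sense of [CK1], with quasiprojective base and connected projective $\pi_0$. For every $m\ge0$ there are a smooth projective variety $X$ and an $m$-quasiisomorphism $M\to RF_{m+1}(X)$.*

*Proof:* The subalgebra of $\mathcal O^\bullet_M$ generated by the components of degrees $\ge-m-1$ defines a projective derived scheme $M'$ of amplitude $\le m+1$. The morphism $M\to M'$ is an $m$-quasiisomorphism. Apply Theorem A to $M'$. ∎

## 5. Nonexistence of virtual classes

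The examples in this section are suggested by the dg-manifolds with base a point, two generators $\varphi_1,\varphi_2$, and
$$Q\varphi_1=a,\qquad Q\varphi_2=b\,\varphi_1,\qquad ab=0.\tag{5.0.1}$$
For $b\ne0$ this dg-manifold is quasiisomorphic to a reduced point, while for $a\ne0$ it is empty. We realize the same phenomenon in all the dimensions claimed in Theorem B.

Given a short exact sequence of vector bundles, we can multiply its extension class by a parameter $t$. This gives a family of bundles equal to the middle term for $t\ne0$ and to the direct sum of the outer terms for $t=0$. All the families of bundles below are obtained in this way.

**(5.1) Proof of Theorem B for $n\ge r+2$.** Let $S=\mathbb P^1\times\mathbb P^1\times\mathbb P^{r-2}$, and write $\mathcal O(i,j)$ for the line bundles pulled back from the first two factors. Put $G=\mathcal O(-1,0)^{\oplus(n-r-2)}$ and
$$V_0=\mathcal O\oplus\mathcal O(-2,0)\oplus\mathcal O(-2,-2)\oplus G.$$
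The Euler sequences of the two lines give exact sequences
$$0\to\mathcal O(-2,-2)\to\mathcal O(-2,-1)^2\to\mathcal O(-2,0)\to0,$$
$$0\to\mathcal O(-2,0)\to\mathcal O(-1,0)^2\to\mathcal O\to0.$$
They define two deformations of $V_0$. For $t\ne0$ these are
$$V'_t=\mathcal O\oplus\mathcal O(-2,-1)^2\oplus G,\qquad V''_t=\mathcal O(-1,0)^2\oplus\mathcal O(-2,-2)\oplus G.$$
Let $X_0,X'_t,X''_t$ be the corresponding projective bundles of lines. They are toric $n$-folds. Let $\beta$ be the class of the section $\mathbb P(\mathcal O)\subset X_0$.

Let $V$ be any of these bundles, and let $Z$ be an effective cycle of class $\beta$ on $\mathbb P(V)$. The bundle $V^*$ is globally generated, hence so is $\mathcal O_{\mathbb P(V)}(1)$. The first Chern class of this line bundle annihilates $\beta$. Therefore every component of $Z$ is contracted to a point by the morphism which $\mathcal O_{\mathbb P(V)}(1)$ defines.

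That morphism embeds the fibers of $\mathbb P(V)\to S$. So each component of $Z$ maps isomorphically onto $S$ and corresponds to a subbundle $\mathcal O\subset V$. Since $\beta$ has degree $1$ over $S$, the cycle $Z$ consists of one such component with multiplicity $1$.

Now $H^0(V''_t)=0$ for $t\ne0$, which gives (b). On the other hand, $H^0(V'_t)=\mathbb C$ for all $t$, so $Z_t=\mathbb P(\mathcal O)$ is the only effective cycle of class $\beta$ on $X'_t$. For $t\ne0$ its normal bundle is $\mathcal O(-2,-1)^2\oplus G$, which has no cohomology. This gives (a). ∎

**(5.2) Proof of Theorem B for $n=r+1$.** Multiplying both the varieties and the divisors by $\mathbb P^{r-2}$, we reduce to $r=2$, $n=3$. On $\mathbb P^3$ consider the rank $7$ bundle $V_0=\mathcal O\oplus\Omega^1\oplus\Omega^2$. The exact sequences
$$0\to\Omega^2\to\mathcal O(-2)^6\to\Omega^1\to0,\qquad0\to\Omega^1\to\mathcal O(-1)^4\to\mathcal O\to0$$
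define two deformations of it. For $t\ne0$ these are
$$V'_t=\mathcal O\oplus\mathcal O(-2)^6,\qquad V''_t=\mathcal O(-1)^4\oplus\Omega^2 .$$

The bundle $V_0(3)$ is globally generated and has no higher cohomology. Take a general morphism $\psi:\mathcal O(-3)^6\to V_0$. By the Bertini theorem for degeneracy loci, $\psi$ drops rank along a smooth curve $C$. By the same theorem, the induced map $\mathcal O(-3)^6\to V_0/\mathcal O$ drops rank along a smooth surface $S\supset C$. Here we use that the loci of corank $2$ have codimensions $6$ and $4$, so they are empty. The degree of $S$ is $18-4-8=6$.

Since $H^1(V_0(3))=0$, the morphism $\psi$ extends to both deformations over a neighborhood of $t=0$. After shrinking this neighborhood, we get two smooth families of curves $C'_t$, $C''_t$ deforming $C$. In the first deformation the summand $\mathcal O$ persists, so we also get smooth sextics $S_t\supset C'_t$. Let $X_0,X'_t,X''_t$ be the blow-ups of $\mathbb P^3$ along these curves. Let $\beta=6H-E$, where $H$ is the hyperplane class and $E$ is the exceptional divisor.

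For any member $(V,C,X)$ of either family, the Hilbert–Burch theorem gives an exact sequence
$$0\to\mathcal O(-3)^6\to V\to\mathcal I_C(6)\to0.$$
As $\mathcal O(-3)$ has no cohomology, we obtain
$$H^i(X,\mathcal O(6H-E))=H^i(\mathbb P^3,\mathcal I_C(6))=H^i(\mathbb P^3,V).\tag{5.2.1}$$
Homological and linear equivalence of divisors coincide on $X$. For $t\ne0$ we have $H^0(V''_t)=0$, which gives (b).

For all $t$ we have $H^0(V'_t)=\mathbb C$. So the only effective divisor of class $\beta$ on $X'_t$ is the strict transform $Z_t\simeq S_t$. For $t\ne0$ the bundle $V'_t$ has no higher cohomology. By (5.2.1), the map $\mathcal O\to\mathcal O(Z_t)$ is then an isomorphism on all cohomology groups. Its cokernel is the normal bundle of $Z_t$, which therefore has no cohomology. This gives (a). ∎

**(5.3) Virtual classes.** Let $Hilb^{sm}_\beta(X)$ be the open part of the Hilbert scheme which parametrizes smooth subvarieties of class $\beta$. A *system of virtual classes in dimensions $(r,n)$* assigns a class
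$$[X,\beta]\in A_*\bigl(Hilb^{sm}_\beta(X)\bigr)_{\mathbb Q}$$
to every smooth projective $n$-fold $X$ and every $\beta\in H_{2r}(X,\mathbb Z)$, subject to two conditions.

(i) Every nondegenerate subvariety, which is an isolated point of $Hilb^{sm}_\beta(X)$, occurs in $[X,\beta]$ with nonzero coefficient.

(ii) Let $\mathcal X\to T$ be a smooth projective family over a smooth curve, with a locally constant family of classes $\beta$. Then the classes $[X_t,\beta]$, $t\in T$, are the Gysin restrictions of one class on the relative scheme $Hilb^{sm}_\beta(\mathcal X/T)$.

**(5.3.1) Theorem.** *Let $1\le r<n$. A system of virtual classes in dimensions $(r,n)$ exists if and only if $r=1$.*

*Proof:* For $r=1$ we restrict the virtual classes of the spaces of stable maps [BF] [LT] to the open locus of embeddings of smooth curves.

Let $r\ge2$, and suppose that a system exists. Consider the two families constructed in (5.1) or (5.2). The scheme $Hilb^{sm}_\beta(X_0)$ has only one point $[Z_0]$, so $[X_0,\beta]=\lambda\,[Z_0]$ for some $\lambda\in\mathbb Q$.

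For the first family, the reduced relative Hilbert scheme is the curve $\{[Z_t]\}$, which is isomorphic to the base. The one-dimensional part of the class in (ii) is a multiple of the fundamental class of this curve. Hence $[X'_t,\beta]=\lambda\,[Z_t]$ for all $t$, and $\lambda\ne0$ by (i).

For the second family, the relative Hilbert scheme is supported over $t=0$. The Gysin restriction to a fiber kills every cycle contained in that fiber, since the normal bundle of the point $0$ in the base is trivial. Hence $\lambda=0$, a contradiction. ∎

**(5.3.2) Remarks.** (a) Consider any moduli spaces which contain $Hilb^{sm}_\beta$ as an open part, compatibly with families. Virtual classes on them satisfying (i) and (ii) would restrict to a system as above. So Theorem 5.3.1 applies to $RHilb^{LCI}$, to the full Hilbert scheme, and to Alexeev's spaces of stable maps.

(b) The proof uses two deformations of $X_0$ which do not lie in a common irreducible family. Indeed, both (a) and (b) of Theorem B give open conditions: the existence of a nondegenerate subvariety of class $\beta$, and the absence of effective cycles of that class. So the theorem does not exclude invariants for special targets with unobstructed deformations, such as Fano or Calabi–Yau manifolds. In particular, it is consistent with the counts of surfaces on Calabi–Yau fourfolds in [BKP]. It also says nothing about moduli of abstract surfaces, whose deformation theory at a smooth surface has amplitude $1$.
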